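\documentclass[12pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[1]{itemsep=0ex, topsep=1ex}

\theoremstyle{plain}
\newtheorem{sbthm}[subsubsection]{Theorem}
\newtheorem{sbprop}[subsubsection]{Proposition}
\newtheorem{sbcor}[subsubsection]{Corollary}
\newtheorem{sblem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{sbrem}[subsubsection]{Remark}
\newtheorem{sbpara}[subsubsection]{}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\La}{\Lambda}
\newcommand{\Sig}{\Sigma}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}

\title{Supersingular primes of elliptic curves over totally imaginary fields}
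\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an elliptic curve over a number field has infinitely many supersingular primes as soon as it has one which is unramified of degree one and has residue characteristic at least $5$. The field need not have a real embedding. It follows that over every number field, almost all elliptic curves have infinitely many supersingular primes. We use the given prime in the way in which Elkies uses a real place. For this, we approximate supersingular elliptic curves over $\Z_p$ by curves over $\Z_p$ with complex multiplication by fields of prime discriminant.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Summary}

\begin{sbpara}\label{conj}
Let $E$ be an elliptic curve over a number field $K$, with invariant $j$. A prime of $K$ is called supersingular if $E$ has good and supersingular reduction there. It is conjectured that $E$ always has infinitely many supersingular primes. The truth of this statement depends only on $j$.

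For curves with complex multiplication, the conjecture follows from the work of Deuring \cite{De}. Elkies proved it for $K=\Q$ in \cite{E1}, and for every $K$ with a real embedding in \cite{E2}. The case which remains is that $\Q(j)$ is totally imaginary.
\end{sbpara}

\begin{sbpara}
We show that in this case, a single supersingular prime of degree one can do the work of the missing real place. The conjecture for a given curve then follows from one point count over a suitable prime field. As a consequence, over any number field, the conjecture holds for a set of elliptic curves of density one.
\end{sbpara}

\begin{sbpara}\label{earlier}
We know of two kinds of earlier results for totally imaginary $\Q(j)$. First, the argument of \cite{E1} applies if a prime congruent to $1$ modulo $4$ divides the norm of the numerator of $j-1728$ to an odd power. This condition forces additive reduction at some prime, so it never holds for a semistable curve. Second, there are results for special curves which are isogenous to their Galois conjugates. Jao \cite{Ja} treated the curves coming from rational points of $X_0(N)/w_N$ for $N=3,5,7,11,13,19$, provided that they are not supersingular at $N$. Quadratic $\Q$-curves of degree $2$ are treated in the preprint \cite{Q2}. A recent account of the state of the problem can be found in \cite[Section 11]{Me}.
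\end{sbpara}

\subsection{Trace zero primes}

\begin{sbpara}
By an elliptic curve over $\Z_p$, we mean a smooth one. We say that an elliptic curve $\cE$ over $\Z_p$ has \emph{trace zero} if $\cE(\F_p)$ has order $p+1$. Its special fiber is then supersingular. For $p\geq 5$, the converse holds by the Hasse bound.

By a \emph{trace zero prime} of $E$, we mean a prime $v$ of $K$ such that $K_v=\Q_p$ and such that $E$ extends to an elliptic curve of trace zero over $\Z_p$. Apart from finitely many exceptions, these are just the supersingular primes of degree one, which are the primes counted by the conjecture of Lang and Trotter \cite{LaT} and its version over $K$.
\end{sbpara}

\begin{sbpara}
By the \emph{minimal polynomial} of $j$, we mean the irreducible polynomial $f\in\Z[X]$ with coprime coefficients and positive leading coefficient such that $f(j)=0$. We write $\ord_p$ for the $p$-adic valuation with $\ord_p(p)=1$.
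\end{sbpara}

\subsection{Main results}

\begin{sbthm}\label{main}
An elliptic curve over a number field which has a trace zero prime has infinitely many supersingular primes.
\end{sbthm}

We deduce this from a more precise statement.

\begin{sbthm}\label{law}
Suppose that $K=\Q(j)$ and that this field is totally imaginary. Let $f$ be the minimal polynomial of $j$. Then the conditions below are equivalent.
\begin{enumerate}
\item[(i)] $E$ has a trace zero prime.
\item[(ii)] For some prime number $p$ and some elliptic curve $\cE$ of trace zero over $\Z_p$, the element $f(1728)f(j(\cE))$ of $\Z_p$ is nonzero and has odd valuation.
\item[(iii)] $E$ has infinitely many trace zero primes.
\end{enumerate}
\end{sbthm}

Both theorems are proved in Section \ref{proofs}. The next two results are deduced from them in Section \ref{conseq}.

\begin{sbthm}\label{density}
Let $K$ be any number field, with ring of integers $O_K$. Consider the pairs $(A,B)\in O_K^2$ such that $|\tau(A)|\leq T^2$ and $|\tau(B)|\leq T^3$ for all embeddings $\tau\colon K\to\C$. The proportion of these pairs for which $y^2=x^3+Ax+B$ is an elliptic curve with infinitely many supersingular primes tends to $1$ as $T\to\infty$.
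\end{sbthm}

\begin{sbcor}\label{quad}
Let $K$ be a quadratic field, and let $v$ be a split or ramified prime of $K$. Suppose that $j$ is integral at $v$, and that its residue is a supersingular invariant different from $0$ and $1728$. Then $E$ has infinitely many supersingular primes.
\end{sbcor}

\begin{sbrem}
We do not prove the conjecture of \ref{conj} in full. Our argument does not supply the first trace zero prime, and some curves have none. For instance, suppose that $K=\Q(j)$ and that all $N$-torsion points of $E$ are rational over $K$ for some $N\geq 3$. Then $K$ is totally imaginary and almost all Frobenius traces are congruent to $2$ modulo $N$, so the conditions of \ref{law} fail. For such a curve the question concerns primes of degree two, about which we prove nothing.
\end{sbrem}

\subsection{Comparison with the real case}

\begin{sbpara}
Let $P_D$ be the class polynomial of a discriminant $D<0$. A prime which divides the resultant of $f$ and $P_D$ and does not split in $\Q(\sqrt D)$ lies under a prime at which $j$ is supersingular. Elkies chooses $D$ so that all the primes already known split. He then uses quadratic reciprocity to find a prime factor which does not split. The nontrivial sign which this requires comes from the real place, and it depends on the position of the real roots of $P_D$ relative to those of $f$. If $f$ has no real root, the real place contributes no sign.
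\end{sbpara}

\begin{sbpara}
We let one known prime $p$ be \emph{inert}. All the roots of $P_D$ are then supersingular modulo $p$, and we make no attempt to compute the $p$-adic valuation of the resultant. But only its parity matters. For the discriminants which we use, $P_D$ has exactly one root in $\Q_p$, and the parity is determined by that root, in the same way as a sign is determined by the real roots. If $f$ also has a root in $\Q_p$, we can change the parity by changing the distance between the two.

So we need to prescribe the position of the $\Q_p$-rational root of $P_D$, while keeping control of $D$. This is achieved by the following theorem, proved in Section \ref{approx}.
\end{sbpara}

\begin{sbthm}\label{CM}
Let $\cE$ be an elliptic curve of trace zero over $\Z_p$, let $n\geq 1$, and let $\Sig$ be a finite set of prime numbers containing $2$ and $p$. Then there are a prime number $\ell>3$ with $\ell\equiv 3\bmod 4$ and a discriminant $D\in\{-\ell,-4\ell\}$ with the following properties.
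\begin{enumerate}
\item[(1)] The prime $p$ does not divide $D$ and is inert in $\Q(\sqrt{-\ell})$.
\item[(2)] Every prime in $\Sig\setminus\{p\}$ splits in $\Q(\sqrt{-\ell})$.
\item[(3)] $P_D$ has a root $x\in\Z_p$ such that $x\equiv j(\cE)\bmod p^n$.
\end{enumerate}
\end{sbthm}

\subsection{Plan of this paper, sources}

\begin{sbpara}
Section \ref{class} collects what we need about class polynomials and derives a parity relation. Section \ref{approx} is independent of it and contains the proof of \ref{CM}. In Section \ref{ss}, we combine the two and give an example.
\end{sbpara}

\begin{sbpara}
The use of quadratic reciprocity in Section \ref{class}, and the congruence \ref{facts}(4) on which it rests, are due to Elkies \cite{E1}. Endomorphisms orthogonal to Frobenius occur in the upper bounds of Kaneko \cite{Kan} and Elkies \cite{E3}. The liftings in Section \ref{lift} are canonical liftings in the sense of Gross \cite{Gr}. Jao \cite{Ja} used primes of an auxiliary quadratic field to position a real root of a class polynomial, and Section \ref{norms} may be viewed as a $p$-adic counterpart of that step.
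\end{sbpara}

\section{Class polynomials}\label{class}

Throughout this section, $\ell>3$ is a prime number with $\ell\equiv 3\bmod 4$. We set $L=\Q(\sqrt{-\ell})$ and take $D\in\{-\ell,-4\ell\}$.

\subsection{Basic facts}

\begin{sbpara}\label{facts}
Let $O_D$ be the order of discriminant $D$ in $L$. The class polynomial $P_D\in\Z[X]$ is the monic irreducible polynomial whose roots are the invariants of the elliptic curves in characteristic $0$ with endomorphism ring $O_D$. Let $H$ be the ring class field of $O_D$, and let $C=\Gal(H/L)$, which is identified with the class group of $O_D$. We use the following known facts.
\begin{enumerate}
\item[(1)] The roots of $P_D$ lie in $H$, and $C$ permutes them simply transitively. The order of $C$ is odd.
\item[(2)] The extension $H/\Q$ is Galois and unramified outside $D$. Every element of $\Gal(H/\Q)\setminus C$ has order $2$ and acts on $C$ by inversion.
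\item[(3)] If a prime number $r$ does not split in $L$, then every root of $P_D$ modulo $r$ is a supersingular invariant.
\item[(4)] We have $P_D\equiv (X-1728)S(X)^2\bmod \ell$ for a monic polynomial $S\in\F_\ell[X]$.
\end{enumerate}
For (1) and (2), see \cite[Sections 6, 7, 9, 11]{Co}. The class number of $L$ is odd by genus theory, and that of $O_{-4\ell}$ is either equal to it or three times as large. Statement (3) is due to Deuring \cite{De}, and (4) is proved in \cite{E1}.
\end{sbpara}

\begin{sblem}\label{roots}\
\begin{enumerate}
\item[(1)] Let $r\nmid D$ be a prime number which is inert in $L$. Then $P_D$ has exactly one root $x_r$ in $\Q_r$, and $x_r\in\Z_r$. The remaining roots form conjugate pairs in the unramified quadratic extension of $\Q_r$.
\item[(2)] Every root of $P_D$ modulo $\ell$ lies in $\F_\ell$.
\end{enumerate}
\end{sblem}

\begin{proof}
(1) The prime $r$ is unramified in $H$, and a Frobenius element $\tau$ at $r$ lies outside $C$. So $\tau$ has order $2$, and the corresponding completion of $H$ is the unramified quadratic extension of $\Q_r$. The number of roots is odd, so $\tau$ fixes a root $x$. If it also fixes $cx$ with $c\in C$, then $cx=\tau cx=c^{-1}x$. This gives $c^2=1$, and hence $c=1$. The fixed root is integral since $P_D$ is monic.

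(2) The prime of $L$ over $\ell$ is generated by $\sqrt{-\ell}$, which belongs to $O_D$ and is prime to the conductor. Its class in $C$ is therefore trivial, and it splits completely in $H$. So all primes of $H$ over $\ell$ have residue field $\F_\ell$.
\end{proof}

\subsection{A parity relation}

\begin{sbpara}\label{rho}
Let $f$ be the minimal polynomial of an algebraic number with no real conjugate. Define an integer $\rho$ by
$$
\rho=\prod_{P_D(x)=0} f(x).
$$
It is nonzero, since $f$ and $P_D$ are irreducible of even and odd degree respectively. It is positive, since $f$ is positive on $\R$ and the nonreal roots of $P_D$ occur in conjugate pairs. Note that $f(1728)$ is positive as well.
\end{sbpara}

\begin{sbprop}\label{parity}\
\begin{enumerate}
\item[(1)] If $r\nmid D$ is inert in $L$, then $\ord_r(\rho)\equiv\ord_r(f(x_r))\bmod 2$.
\item[(2)] Suppose that $\ell\nmid f(1728)\rho$. Then the number of prime numbers $r$ which are inert in $L$ and for which $\ord_r(f(1728)\rho)$ is odd is an even number.
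\end{enumerate}
\end{sbprop}

\begin{proof}
(1) Let $x,x'$ be a conjugate pair as in \ref{roots}(1). Then $f(x)$ and $f(x')$ have the same valuation, and it is an integer because the extension is unramified. So this pair makes an even contribution to $\ord_r(\rho)$.

(2) By \ref{facts}(4), we have $\rho\equiv f(1728)s^2\bmod\ell$, where $s\in\F_\ell$ is the product of the values of $f$ at the roots of $S$. Hence the positive integer $f(1728)\rho$ is a nonzero square modulo $\ell$. By quadratic reciprocity, a prime number $r\neq\ell$ is inert in $L$ exactly when $\left(\frac{r}{\ell}\right)=-1$. The assertion follows from the multiplicativity of the Legendre symbol.
\end{proof}

\section{Approximation by curves with complex multiplication}\label{approx}

This section is devoted to Theorem \ref{CM}. We fix an elliptic curve $\cE$ of trace zero over $\Z_p$, and we denote its special fiber by $\bar E$. The case $p=2$ is allowed.

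We will find an endomorphism $b$ of $\bar E$ over $\F_{p^2}$ such that $b^2=-\ell$, and we will lift $\bar E$ together with $b$. We take $b$ to anticommute with Frobenius. This is what makes the lifted curve defined over $\Z_p$.

\subsection{Endomorphisms which anticommute with Frobenius}

\begin{sbpara}\label{quat}
Let $\pi$ be the Frobenius endomorphism of $\bar E$. Its trace is zero, so $\pi^2=-p$. In particular, all geometric endomorphisms of $\bar E$ are defined over $\F_{p^2}$. They form a maximal order $\cO$ in the quaternion algebra over $\Q$ ramified at $p$ and $\infty$.

For a prime number $q$, a subscript $q$ will indicate the tensor product with $\Z_q$. For $q\neq p$, the ring $\cO_q$ is the full ring of $\Z_q$-linear endomorphisms of the Tate module $T_q\bar E$. The ring $\cO_p$ is the endomorphism ring of the formal group of $\bar E$ over $\F_{p^2}$. See \cite{De} or \cite[Chapter 42]{Vo}.
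\end{sbpara}

\begin{sbpara}\label{lattice}
Define
$$
R=\{a\in\cO\mid a\pi=\pi a\},\qquad \La=\{b\in\cO\mid b\pi=-\pi b\}.
$$
The same equations define $R_q$ and $\La_q$ in $\cO_q$. The ring $R$ consists of the endomorphisms defined over $\F_p$, and it is an order in the imaginary quadratic field $M=\Q(\pi)$. Since $R$ contains $\pi$, it contains $2O_M$, where $O_M$ is the maximal order. We write $a\mapsto\bar a$ for the conjugation of $M$.

The group $\La$ is a left $R$-module. For $b\in\La_q$ and $a\in R_q$, we have $ba=\bar ab$. Such a $b$ is conjugate to $-b$, so its reduced trace is zero and
$$
b^2=-\Nrd(b),
$$
where $\Nrd$ is the reduced norm. If $\beta\in\La_q$ is a unit of $\cO_q$, then $\La_q=R_q\beta$, because $b\beta^{-1}$ commutes with $\pi$ for each $b\in\La_q$.
\end{sbpara}

\begin{sblem}\label{betaq}
For every prime number $q\neq p$, there is an element $\beta_q\in\La_q$ such that $\beta_q^2=1$.
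\end{sblem}

\begin{proof}
Write $R_q=\Z_q\oplus\Z_q\theta$. The quotient $\cO_q/R_q$ is torsion-free, so $\theta$ does not act as a scalar on $T_q\bar E/qT_q\bar E$. Hence there is an $e\in T_q\bar E$ such that $e$ and $\theta e$ form a basis. In other words, $T_q\bar E$ is free of rank one over $R_q$ with generator $e$. Define $\beta_q\in\cO_q$ by $\beta_q(ae)=\bar ae$ for $a\in R_q$. Then $\beta_q^2=1$, and $\beta_q\pi=\bar\pi\beta_q=-\pi\beta_q$.
\end{proof}

We next construct a unit in $\La_p$. Let $W$ be the ring of integers of the unramified quadratic extension of $\Q_p$, and let $\sigma$ be its nontrivial automorphism. Let $G$ be the formal group law over $\Z_p$ attached to a Weierstrass equation of $\cE$.

\begin{sblem}\label{LT}
There is a homomorphism of $\Z_p$-algebras $W\to\End(G\otimes W)$. If $[w]\in\cO_p$ denotes the reduction of the image of $w\in W$, then $\pi[w]=[\sigma(w)]\pi$.
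\end{sblem}

\begin{proof}
Let $g(X)\in\Z_p[[X]]$ be the multiplication by $-p$ on $G$. Its linear term is $-pX$. On the reduction of $G$, the endomorphism $\pi$ is given by $X^p$. Since $\pi^2=-p$, we have $g(X)\equiv X^{p^2}\bmod p$. So $g$ is a Lubin--Tate series for the ring $W$ and the uniformizer $-p$.

By \cite{LuT}, there is only one formal group law over $W$ which admits $g$ as an endomorphism, and so this law is $G$. Again by \cite{LuT}, for each $w\in W$ there is a unique series $g_w=wX+\cdots$ over $W$ which commutes with $g$, and $w\mapsto g_w$ is a homomorphism $W\to\End(G\otimes W)$ which extends the natural action of $\Z_p$. As $g$ has coefficients in $\Z_p$, the uniqueness shows that applying $\sigma$ to the coefficients of $g_w$ gives $g_{\sigma(w)}$. Hence $g_w(X)^p\equiv g_{\sigma(w)}(X^p)\bmod p$, which is the stated relation.
\end{proof}

\begin{sbpara}\label{betap}
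Fix a unit $\iota\in W$ such that $\sigma(\iota)=-\iota$. If $p=2$, we take $\iota=1+2\zeta$ for a primitive cube root of unity $\zeta$, so that $\iota^2=-3$. Set $\beta_p=[\iota]$. By \ref{LT}, it belongs to $\La_p$, and it is a unit of $\cO_p$.

With the elements $\beta_q$ of \ref{betaq}, we now have $\La_q=R_q\beta_q$ for every prime number $q$.
\end{sbpara}

\subsection{Liftings}\label{lift}

\begin{sbpara}\label{ST}
We recall two results from \cite[1.1.3 and 1.2.1]{Kat}. Let $A$ be an Artinian local ring whose residue field $\kappa$ has characteristic $p$.
\begin{enumerate}
\item[(1)] (Serre--Tate) The category of elliptic curves over $A$ is equivalent to the category of triples formed by an elliptic curve $E_0$ over $\kappa$, a $p$-divisible group $\Gamma$ over $A$, and an isomorphism $\Gamma\otimes\kappa\to E_0[p^\infty]$.
\item[(2)] (Drinfeld) For a $p$-divisible group $\Gamma$ over $A$, the reduction map $\End(\Gamma)\to\End(\Gamma\otimes\kappa)$ is injective, and its cokernel is killed by a power of $p$.
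\end{enumerate}
Formal elliptic curves and their homomorphisms are algebraizable, so (1) also holds over $\Z_p$ and over $W$.
\end{sbpara}

\begin{sbprop}\label{near}
Given $n\geq 1$, there is an integer $k$ with the following property. Let $b\in\La$ satisfy $b\equiv\beta_p\bmod p^k\La_p$. Then:
\begin{enumerate}
\item[(1)] We have $b^2=c^2\iota^2$ for some $c\in\Z_p^\times$.
\item[(2)] There is an elliptic curve $\cE'$ over $\Z_p$ with special fiber $\bar E$ such that $j(\cE')\equiv j(\cE)\bmod p^n$ and such that $b$ lifts to an endomorphism of $\cE'\otimes W$.
\item[(3)] If $p=2$, then $(1+b)/2$ belongs to $\cO$ and also lifts to $\cE'\otimes W$.
\end{enumerate}
\end{sbprop}

\begin{proof}
Let $\Gamma=\cE[p^\infty]$. Since $\bar E$ is supersingular, this is the $p$-divisible group of $G$. By \ref{ST}(2), we can take $k\geq 3$ so large that every element of $p^{k-1}R_p$ lifts to an endomorphism of $\Gamma\otimes\Z/p^n\Z$.

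Write $b=\alpha\beta_p$ with $\alpha\in 1+p^kR_p$. The binomial series gives an element $\gamma\in 1+p^{k-1}R_p$ such that $\gamma^2=\alpha$. Put $c=\gamma\bar\gamma\in\Z_p^\times$. From $\beta_p\gamma^{-1}=\bar\gamma^{-1}\beta_p$, we obtain
$$
\gamma[c\iota]\gamma^{-1}=c\,\gamma\bar\gamma^{-1}\beta_p=\gamma^2\beta_p=b.
$$
Squaring gives (1).

The element $\gamma$ is an automorphism of $\bar E[p^\infty]=\Gamma\otimes\F_p$ which is defined over $\F_p$. Let $\cE'$ be the elliptic curve over $\Z_p$ which corresponds to the triple $(\bar E,\Gamma,\gamma)$. The curve $\cE$ itself corresponds to $(\bar E,\Gamma,1)$. By the choice of $k$, both $\gamma$ and $\gamma^{-1}$ lift to $\Gamma\otimes\Z/p^n\Z$. So the two triples are isomorphic over $\Z/p^n\Z$, and $j(\cE')\equiv j(\cE)\bmod p^n$.

By \ref{ST}(1), an element $u\in\cO$ lifts to $\cE'\otimes W$ if $\gamma^{-1}u\gamma$ lifts to $\Gamma\otimes W$. By \ref{LT}, this is the case whenever $\gamma^{-1}u\gamma=[w]$ for some $w\in W$. Taking $u=b$ and $w=c\iota$, we obtain (2).

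Finally, let $p=2$. Then $w=(1+c\iota)/2=(1+c)/2+c\zeta$ belongs to $W$. Hence $(1+b)/2=\gamma[w]\gamma^{-1}$ belongs to $\cO_2$. It clearly belongs to $\cO_q$ for odd $q$. So it belongs to $\cO$, and it lifts by the criterion just used.
\end{proof}

\subsection{Elements of prime norm}\label{norms}

\begin{sbprop}\label{prime}
Let $\Sig$ be a finite set of prime numbers containing $2$ and $p$, and let $k\geq 1$. There are infinitely many prime numbers of the form $\Nrd(b)$, where $b\in\La$ satisfies $b\equiv\beta_q\bmod q^k\La_q$ for all $q\in\Sig$.
\end{sbprop}

\begin{proof}
By the Chinese remainder theorem, some $b_0\in\La$ satisfies these congruences. It is a unit of $\cO_q$ for each $q\in\Sig$. For $q\notin\Sig$, we have $R_q=(O_M)_q$, and we write $b_0=a_q\beta_q$ with $a_q\in R_q$. Here $a_q$ is a unit unless $q$ divides $\Nrd(b_0)$. Let $\mathfrak a$ be the ideal of $O_M$ which is prime to $\Sig$ and is generated by $a_q$ at each $q\notin\Sig$. Its norm is $\Nrd(b_0)$, since these two positive integers have the same valuation at every prime.

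Let $m=2\prod_{q\in\Sig}q^k$. Every ray class of $M$ modulo $m$ contains infinitely many prime ideals of degree one \cite[Chapter VII, 13.2]{Ne}. So there are infinitely many such ideals of the form $\mathfrak l=a\mathfrak a$, where $a\in M^\times$ lies in $1+m(O_M)_q$ for all $q\in\Sig$.

Set $b=ab_0\in\La\otimes\Q$. For $q\notin\Sig$, the element $aa_q$ generates $\mathfrak l_q$ and is therefore integral, so $b\in\La_q$. For $q\in\Sig$, we have $a\in 1+q^kR_q$ because $2O_M\subset R$. So $b\in\La_q$ and $b\equiv b_0\equiv\beta_q\bmod q^k\La_q$. Thus $b$ belongs to $\La$ and satisfies the congruences. Its reduced norm is the norm of $\mathfrak l$, which is a prime number.
\end{proof}

\begin{sbpara}
We now prove Theorem \ref{CM}. Take $k\geq 3$ as in \ref{near}. By \ref{prime}, there is a $b\in\La$ such that $b\equiv\beta_q\bmod q^k\La_q$ for all $q\in\Sig$, and such that $b^2=-\ell$ for a prime number $\ell>3$ outside $\Sig$.

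For $q\in\Sig\setminus\{p\}$, we have $-\ell=b^2\equiv\beta_q^2=1\bmod q^3$. So $-\ell$ is a square in $\Z_q$, which gives (2). By \ref{near}(1), we have $-\ell=c^2\iota^2$, so $p$ is inert in $\Q(\sqrt{-\ell})$. These two formulas also show that $\ell\equiv 7\bmod 8$ if $p$ is odd, and that $\ell\equiv 3\bmod 8$ if $p=2$.

Let $\cE'$ be as in \ref{near}(2). The endomorphism ring of its geometric generic fiber is an order of $\Q(\sqrt{-\ell})$ which contains $\sqrt{-\ell}$. Hence the discriminant $D$ of this order is $-\ell$ or $-4\ell$. If $p=2$, then $D=-\ell$ by \ref{near}(3). In all cases $p\nmid D$, which completes (1). The element $x=j(\cE')$ of $\Z_p$ is a root of $P_D$ and satisfies (3). \qed
\end{sbpara}

\section{Supersingular primes}\label{ss}

\subsection{Proofs of the main theorems}\label{proofs}

\begin{sblem}\label{move}
Let $f$ be the minimal polynomial of an algebraic number with no real conjugate. Suppose that $f(j(\cE_0))=0$ for an elliptic curve $\cE_0$ of trace zero over $\Z_p$. Then condition (ii) of \ref{law} holds.
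\end{sblem}

\begin{proof}
Take a Weierstrass equation of $\cE_0$ over $\Z_p$, with the usual notation for its coefficients and invariants. For $t\in p\Z_p$, let $\cE_t$ be the curve obtained by replacing $a_6$ with $a_6+t$. It has the same special fiber as $\cE_0$, so it is an elliptic curve of trace zero. This substitution leaves $c_4$ unchanged and replaces $c_6$ with $c_6-864t$. Hence
$$
j(\cE_t)=\frac{1728\,c_4^3}{c_4^3-(c_6-864t)^2}.
$$
As $f$ has no rational root, $j(\cE_0)$ is neither $0$ nor $1728$. So $c_4c_6\neq 0$, and the derivative of $j(\cE_t)$ at $t=0$ is nonzero. The roots of $f$ are simple, and therefore the rational function $f(j(\cE_t))$ of $t$ has a simple zero at $t=0$.

It follows that $\ord_p(f(j(\cE_t)))-\ord_p(t)$ is constant for all sufficiently small $t\neq 0$. For large $s$, one of the two choices $t=p^s$ and $t=p^{s+1}$ then gives a curve $\cE=\cE_t$ as required.
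\end{proof}

\begin{sbpara}
We prove Theorem \ref{law}. The implication (iii) $\Rightarrow$ (i) is trivial, and (i) $\Rightarrow$ (ii) follows from \ref{move}.

Assume (ii). Let $\Sig$ be any finite set of prime numbers which contains
\begin{itemize}
\item $2$, $3$ and $p$,
\item the prime factors of $f(1728)$, of the leading coefficient of $f$, and of the discriminant of $f$, and
\item the residue characteristics of the primes of bad reduction of $E$.
\end{itemize}
It is enough to find a trace zero prime of $E$ with residue characteristic outside $\Sig$.

Apply \ref{CM} with $n>\ord_p(f(j(\cE)))$. We obtain $\ell$, $D$ and $x$, and we use the notation of Section \ref{class}. All primes of $\Sig$ are unramified in $L$, so $\ell\notin\Sig$.

\medskip

{\bf Claim.} There is a prime number $r\notin\Sig$ which does not split in $L$ and such that $f$ and $P_D$ have a common root in $\F_r$.

\medskip

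If $\ell$ divides $\rho$, then $f$ and $P_D$ have a common root modulo $\ell$. It lies in $\F_\ell$ by \ref{roots}(2), and we take $r=\ell$.

Suppose that $\ell$ does not divide $\rho$. By \ref{roots}(1), $x$ is the root $x_p$. By the choice of $n$, the elements $f(x)$ and $f(j(\cE))$ have the same valuation. So (ii) and \ref{parity}(1) show that $\ord_p(f(1728)\rho)$ is odd. By \ref{parity}(2), there is an inert prime $r\neq p$ such that $\ord_r(f(1728)\rho)$ is odd. It does not belong to $\Sig$, since all primes of $\Sig\setminus\{p\}$ split. In particular, $r$ divides neither $D$ nor $f(1728)$. Applying \ref{parity}(1) to $r$, we find that $\ord_r(f(x_r))$ is odd, and hence positive. The residue of $x_r$ is then a common root in $\F_r$. This proves the claim.

Let $a\in\F_r$ be the common root. It is a supersingular invariant by \ref{facts}(3). Since $r\notin\Sig$, it is a simple root of $f$ modulo $r$, and it lifts to a root of $f$ in $\Z_r$ by Hensel's lemma. This root defines an embedding of $K=\Q(j)$ into $\Q_r$, and so a prime $v$ with $K_v=\Q_r$ at which $j$ reduces to $a$. The curve $E$ has good reduction at $v$, and the reduction is supersingular. As $r\geq 5$, the prime $v$ is a trace zero prime. \qed
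\end{sbpara}

\begin{sbpara}\label{descent}
We prove Theorem \ref{main}. Let $E_1$ be an elliptic curve over $\Q(j)$ with invariant $j$. It suffices to show that $E_1$ has infinitely many supersingular primes, since almost all primes of $K$ above them are supersingular for $E$.

If $\Q(j)$ has a real embedding, this is the theorem of \cite{E2}. Otherwise, the model of $E$ at the given trace zero prime is a curve $\cE_0$ as in \ref{move}. So condition (ii) of \ref{law} holds, and we apply that theorem to $E_1$. \qed
\end{sbpara}

\subsection{Consequences}\label{conseq}

\begin{sbpara}
We prove Theorem \ref{density}. Let $p\geq 5$ be a prime number which splits completely in $K$, and choose a prime $v_p$ of $K$ above it. By \cite{De}, there is an elliptic curve $y^2=x^3+ax+b$ over $\F_p$ with $p+1$ points. The pairs $(u^4a,u^6b)$ with $u\in\F_p^\times$ define isomorphic curves, and at least $(p-1)/6$ of these pairs are distinct. If $(A,B)$ reduces to one of them modulo $v_p$, then $y^2=x^3+Ax+B$ is an elliptic curve with $v_p$ as a trace zero prime, and \ref{main} applies to it.

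Let $P$ be a finite set of such prime numbers $p$. As $T\to\infty$, the pairs $(A,B)$ in the statement become equidistributed modulo $\prod_{p\in P}v_p$. So the upper limit of the proportion of exceptional pairs is at most
$$
\prod_{p\in P}\left(1-\frac{p-1}{6p^2}\right).
$$
The sum of $1/p$ over the primes which split completely in $K$ diverges. Hence this product tends to $0$ as $P$ exhausts them. \qed
\end{sbpara}

\begin{sbpara}
We prove Corollary \ref{quad}. By \cite{E2}, we may assume that $K=\Q(j)$ and that $K$ is imaginary. Let $p$ be the residue characteristic of $v$. In characteristics $2$ and $3$ the only supersingular invariant is $0$, so $p\geq 5$.

Let $z\in\Z_p$ have the same residue as $j$. The equation
$$
y^2+xy=x^3-\frac{36}{z-1728}\,x-\frac{1}{z-1728}
$$
has invariant $z$, and its discriminant $z^2/(z-1728)^3$ is a unit. So it defines an elliptic curve of trace zero over $\Z_p$.

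If $v$ is split, we take for $z$ the image of $j$ in $K_v$ and apply \ref{move}. If $v$ is ramified, write $j=z+u\sqrt d$, where $d$ is a squarefree integer divisible by $p$ and where $z,u\in\Q$ are integral at $p$, with $u\neq 0$. Up to a unit of $\Z_p$, the polynomial $f$ is $(X-z)^2-u^2d$. Thus $\ord_p(f(z))$ is odd, and $f(1728)$ is a unit. In both cases, condition (ii) of \ref{law} holds. \qed
\end{sbpara}

\subsection{An example}

\begin{sbpara}
Let $K=\Q(i)$, and consider
$$
E\colon\; y^2=x^3+(2+i)x+1.
$$
Its discriminant is $-16(35+44i)$, the element $35+44i$ has norm $29\cdot 109$, and
$$
j-1728=-\frac{2^6\,3^6}{35+44i}.
$$
So $\Q(j)=K$, and no prime congruent to $1$ modulo $4$ divides the norm of the numerator of $j-1728$. The invariant $j$ has a pole at exactly one of the two primes over $29$, so $E$ is not geometrically isogenous to its conjugate. Thus none of the results recalled in \ref{conj} and \ref{earlier} applies.

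The reduction of $E$ at $(2+i)$ is the curve $y^2=x^3+1$ over $\F_5$, which has $6$ points. By \ref{law}, the curve $E$ is supersingular at infinitely many split primes of $\Q(i)$.
\end{sbpara}

\begin{sbpara}
The last step used only a congruence. The conjecture of \ref{conj} therefore holds for every curve $y^2=x^3+Ax+B$ with $A,B\in\Z[i]$ such that $2+i$ divides $A$ and does not divide $B$. Similarly, $5$ is a supersingular invariant in characteristic $13$. So by \ref{quad}, the conjecture holds for every elliptic curve over $\Q(i)$ such that $j\equiv 5\bmod (3+2i)$.
\end{sbpara}

\end{document}
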